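\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{cor}{Corollary}
\newtheorem*{question}{Question}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ddb}{\sqrt{-1}\partial\overline\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}

\title[K\"ahler manifolds of finite volume and bounded curvature]{\bf Complete K\"ahler manifolds of finite volume and bounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Yau asked whether a complete K\"ahler manifold of finite volume and bounded curvature can be compactified. We show that the answer is no in every dimension $n\geq 2$, and that it is yes if the bisectional curvature is nonpositive. In the latter case a finite cover is a flat torus bundle over a quasi-projective manifold of log general type, whose dimension is the maximal rank of the Ricci tensor. If there is no flat factor, we also show that bounds on the curvature and the volume leave only finitely many fundamental groups.
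\end{abstract}
\maketitle

\section{\bf Introduction}

A complete Riemann surface of finite area and bounded curvature has finite total curvature. By Huber's theorem \cite{Hu}, it is a compact Riemann surface with finitely many punctures. In higher dimensions, Siu and Yau \cite{SY} proved that a complete K\"ahler manifold of finite volume with negatively pinched sectional curvature is quasi-projective. Yau's problem list \cite{Y} asks whether the pinching is needed.

\begin{question}
Let $M$ be a complete K\"ahler manifold of finite volume and bounded curvature. Is $M$ Zariski open in a compact K\"ahler manifold? If the bisectional curvature is negative, is the automorphism group of $M$ finite?
\end{question}

Yau asks for a projective compactification. We have weakened this, since $M$ could be a non-algebraic torus. The closest earlier result is due to Mok and Zhong \cite{MZ}.

\begin{theorem}[Mok--Zhong]
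A complete K\"ahler manifold with finite volume, bounded curvature, negative Ricci curvature and finite topological type is quasi-projective.
\end{theorem}

Nadel and Tsuji \cite{NT} treated pseudoconcave manifolds, and Yeung \cite{Ye} replaced the topological hypothesis by further geometric ones. All of these results require a negative definite Ricci tensor, which is the source of pluricanonical forms. Our first theorem allows the Ricci tensor to degenerate, even at every point, and assumes nothing about the topology.

\begin{theorem}\label{main}
Let $(M^n,g)$ be a complete K\"ahler manifold of finite volume with bounded nonpositive bisectional curvature. Then $M$ is biholomorphic to a Zariski open subset of a compact K\"ahler manifold.

Let $r$ be the maximal rank of the Ricci tensor. Then a finite cover of $M$ is a holomorphic fiber bundle, locally a metric product, whose fiber is a flat complex torus and whose base is an $r$-dimensional quasi-projective manifold of log general type. If $r=n$, then $M$ itself is quasi-projective of log general type, and its automorphism group is finite.
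\end{theorem}

In particular, $r=n$ exactly when the universal cover has no Euclidean factor. For compact $M$ the fibration was conjectured by Yau. It was obtained by Wu and Zheng \cite{WZ} for real analytic metrics and by Liu \cite{L} in general.

\begin{cor}\label{top}
A complete K\"ahler manifold of finite volume with bounded nonpositive sectional or bisectional curvature is diffeomorphic to the interior of a compact manifold with boundary.
\end{cor}

The Riemannian analogue of corollary \ref{top} is false. Gromov \cite{Gro}, \cite{BGS} glued infinitely many products of a surface with a circle, interchanging the circles and letting their lengths tend to zero. The result has finite volume, bounded nonpositive curvature and infinite topological type. If the sign condition is dropped, infinite topology also occurs in the K\"ahler category. Thus the first question has a negative answer in general.

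\begin{theorem}\label{example}
For every $n\geq2$ there is a complete K\"ahler manifold $M^n$ of finite volume and bounded curvature with $b_2(M)=\infty$. It is not homeomorphic to a Zariski open subset of any compact complex space.
\end{theorem}

For complete manifolds of finite volume and bounded curvature, the picture is therefore as follows.
\begin{itemize}
\item Nonpositive sectional curvature does not imply finite topological type \cite{Gro}.
\item It does if the metric is real analytic \cite{Gro}, \cite{BGS}.
\item It does if the metric is K\"ahler and merely smooth (corollary \ref{top}).
\item The K\"ahler condition alone does not (theorem \ref{example}).
\end{itemize}

Our last result is a uniform version of corollary \ref{top}. It is a counterpart of the finiteness theorems of Wang \cite{W} for lattices and of Gromov \cite{Gro} for negative curvature.

\begin{theorem}\label{finite}
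Fix $n$ and $v>0$. Consider the complete K\"ahler $n$-manifolds with nonpositive bisectional curvature, $\Ric\geq-g$ and volume at most $v$, whose universal cover has no Euclidean factor. Their volumes are bounded below by a constant $c(n)>0$. Only finitely many fundamental groups and integral homology groups occur among them. In particular, those with nonpositive sectional curvature fall into finitely many homotopy types.
\end{theorem}

\begin{remark}
Theorem \ref{finite} also fails in the Riemannian case. Graph manifolds violate the lower volume bound, and hyperbolic Dehn fillings violate the finiteness. We do not know whether a counterexample to Yau's question can have finite topological type.
\end{remark}

The starting point of the proof of theorem \ref{main} is the idea of Liu \cite{L}, which builds on B\"ohm and Wilking \cite{BW}. The Ricci flow need not preserve the sign of the bisectional curvature, but for a short time the Ricci tensor continues to dominate the full curvature tensor. So, apart from a flat factor, the Ricci curvature becomes negative at once. We then work with two equivalent metrics. The evolved metric provides pluricanonical forms and closes up the flat leaves. The initial metric provides the Hartogs extension property and excludes algebraic copies of $\C^*$, and these two facts replace the topological hypothesis of Mok and Zhong. Our construction of the function field follows the scheme of \cite{D2} and \cite{MZ}. Theorem \ref{example} is a toric construction. Theorem \ref{finite} combines the proof of theorem \ref{main} with the boundedness theorems of Hacon, McKernan and Xu \cite{HMX1}, \cite{HMX2}.

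\section{\bf Preliminaries}

Manifolds are connected. We write $\omega$ for the K\"ahler form, $\Ric$ for both the Ricci tensor and the Ricci form, and $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$ on functions. On a complete space, $\chi=\chi_\rho$ is a Lipschitz cutoff which equals $1$ on the ball $B(\rho)$ about a fixed point, vanishes outside $B(2\rho)$, and has $|\nabla\chi|\leq1/\rho$.

\medskip
\textbf{The Ricci flow.}
Let $(M,g)$ be complete K\"ahler with bounded curvature. By Shi \cite{Shi}, the equation $\partial_tg=-\Ric$ has a K\"ahler solution on a short closed time interval, with uniformly bounded curvature and $|\nabla R|\leq C/\sqrt t$. The metrics $g(t)$ are uniformly equivalent. There is also a smooth proper function $\varrho\geq1$ with bounded complex Hessian. In evolving unitary frames,
\begin{align}
(\partial_t-\Delta)R_{u\bar ux\bar x}&=Q(R)_{u\bar ux\bar x}:=\sum_{p,q}\big(R_{u\bar up\bar q}R_{q\bar px\bar x}-|R_{u\bar px\bar q}|^2+|R_{u\bar xp\bar q}|^2\big),\label{evR}\\
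(\partial_t-\Delta)R_{i\bar j}&=\sum_{p,q}R_{i\bar jp\bar q}R_{q\bar p}.\label{evRic}
\end{align}
We use Hamilton's strong maximum principle \cite[Lemma 8.2]{Ha}, whose proof is local, in the form applied in \cite{BW} and \cite{L}. If a Hermitian form $P\geq0$ satisfies $(\partial_t-\Delta)P\geq0$, then on some interval $(0,\delta)$ its kernel is a parallel subbundle independent of $t$.

\medskip
\textbf{Extension theorems.}
The first result is due to Griffiths \cite{Gri} and Shiffman \cite{Sf}.

\begin{theorem}\label{hartogs}
Let $Y$ be a complete K\"ahler manifold with nonpositive holomorphic sectional curvature. Every holomorphic map from a domain in $\C^d$ to $Y$ extends to the envelope of holomorphy.
\end{theorem}

In particular, such maps extend from a Hartogs figure to the polydisc, and across analytic sets of codimension at least two. The second result is an $L^1$ form of the Ohsawa--Takegoshi theorem. The argument is that of Berndtsson and P\u aun \cite{BP}.

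\begin{lemma}\label{OT}
Let $\Omega$ be a Stein manifold, $f:\Omega\to\C^r$ a local biholomorphism, $\ell\subset\C^r$ an affine line, and $\varphi$ a smooth plurisubharmonic function on $\Omega$. Every holomorphic function $u$ on $f^{-1}(\ell)$ with $I=\int|u|e^{-\varphi}<\infty$ has a holomorphic extension $U$ to $\Omega$ with
$$\int_\Omega|U|e^{-\varphi}(1+|f|^2)^{-r}<\infty.$$
The measures are the pullbacks of Lebesgue measure.
\end{lemma}

\begin{proof}
We may assume $r\geq2$. The corresponding $L^2$ statement holds on every Stein open subset and for every plurisubharmonic weight, with a constant $C$ depending only on $\ell$ \cite{OT}, \cite{D3}. Let $\Omega'\Subset\Omega$ be Stein, and let $\|\cdot\|$ be the above weighted $L^1$ norm on $\Omega'$. By Cartan's theorem B there are extensions of finite norm. Given one, $U$, apply the $L^2$ theorem with the weight $\varphi+\log(|U|+\eta)$, where $\eta>0$. By Cauchy--Schwarz, the resulting extension $U'$ satisfies $\|U'\|^2\leq CI(\|U\|+\eta\|1\|)$. Hence the infimum of the norms of all extensions is at most $CI$. Now exhaust $\Omega$ and use Montel's theorem.
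\end{proof}

\textbf{Lattices.}
We need three classical facts, all in \cite{Ra}.
\begin{itemize}
\item (Auslander) If $\Gamma$ is a discrete subgroup and $V$ a closed connected solvable normal subgroup of a Lie group, then the identity component of $\overline{\Gamma V}$ is solvable.
\item (Mostow) A lattice in a connected solvable Lie group meets the nilradical in a cocompact lattice.
\item (Malcev) A lattice in a simply connected nilpotent Lie group meets the center in a lattice.
\end{itemize}

\section{\bf The proof of theorem \ref{main}}

Let $g(t)$ be the Ricci flow starting at $g$. We begin with Liu's estimate \cite{L}. We prove it in a linear form, which is convenient on a noncompact manifold.

\begin{prop}\label{flow}
For small $t\geq0$ and all $(1,0)$ vectors $u,x$,
\begin{equation}\label{dom}
|R_{u\bar ux\bar x}|\leq-3\Ric(u,\bar u)|x|^2.
\end{equation}
There are $\delta>0$ and a holomorphic splitting of the universal cover, independent of $t$ and preserved by the deck group, such that
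$$(\tilde M,g(t))=\C^k\times(Y,h(t))\qquad(0\leq t<\delta),$$
and $\Ric(h(t))<0$ for $0<t<\delta$.
\end{prop}

\begin{proof}
For a K\"ahler curvature tensor $S$, let $P_S$ be minus its Ricci tensor. For $a\in[2,3]$ and unit vectors $u,x$, consider the linear functionals
$$L(S)=aP_S(u,\bar u)\pm S_{u\bar ux\bar x}.$$
Suppose they are all nonnegative at $S$. Then $P_S\geq0$, and the Hermitian form $S(\cdot,\bar\cdot,x,\bar x)$ lies between $-3P_S$ and $3P_S$. Cauchy--Schwarz and polarization in $x$ give
$$|S_{u\bar vp\bar q}|^2\leq C(n)P_S(u,\bar u)P_S(v,\bar v)$$
for unit vectors. By \eqref{evR},
\begin{equation}\label{Q}
|L(Q(S))|\leq C(n)|S|\,P_S(u,\bar u).
\end{equation}

Let $I_{i\bar jk\bar l}=-(g_{i\bar j}g_{k\bar l}+g_{i\bar l}g_{k\bar j})$, so that $L(I)\geq2$. As $R$ is bounded, there is $\lambda_0$ such that $L(R+\lambda I)>0$ for all $L$ and all $\lambda\geq\lambda_0$. Choose $C_1,C_2$ such that, for $0\leq\lambda\leq\lambda_0$,
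$$C(n)|R+\lambda I|\leq C_1,\qquad |L(Q(R+\lambda I))-L(Q(R))|\leq C_2\lambda.$$
For $t\leq1/C_1$ put $a=2+C_1t$, $\lambda=\eta e^{At}\varrho$ and $S=R+\lambda I$. Here $\eta>0$, and $A$ is so large that $(\partial_t-\Delta)\lambda>C_2\lambda$.

At $t=0$ all $L(S)$ are positive, because the bisectional curvature is nonpositive. They are also positive outside a compact set. If one of them ever vanishes, consider the first time and a point where this happens, and extend $u,x$ by radial parallel transport. At that point $\lambda\leq\lambda_0$, and \eqref{Q} gives
\begin{align*}
0\geq(\partial_t-\Delta)L(S)&=C_1P_S(u,\bar u)+L(Q(R))+L(I)(\partial_t-\Delta)\lambda\\
&\geq-C_2\lambda+2(\partial_t-\Delta)\lambda>0.
\end{align*}
This is impossible. Letting $\eta\to0$ proves \eqref{dom}.

By \eqref{evRic} and \eqref{dom}, the form $P=-e^{Ct}\Ric\geq0$ satisfies $(\partial_t-\Delta)P\geq0$ for large $C$. Hence for $0<t<\delta$ the Ricci kernel is parallel and independent of $t$. This holds in $TM$ as well as in the evolving frames, since the frames do not move along the kernel. By \eqref{dom}, the curvature vanishes on the kernel. By the flow equation, its metric and its orthogonal complement are independent of $t$. By continuity it is also parallel and flat for $g(0)$. De Rham's theorem gives the splitting.
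\end{proof}

Fix $\tau\in(0,\delta)$, and put $h=h(\tau)$ and $h_0=h(0)$. For now let $r$ denote $\dim Y=n-k$; we identify it with the Ricci rank at the end. If $r=0$, then $M$ is flat of finite volume, hence compact, and Bieberbach's theorem applies. So assume $r\geq1$. Let $\Gamma$ be the deck group, $V\cong\C^k$ the group of translations of the first factor, and $G_Y$ the group of holomorphic isometries of $(Y,h)$. Then $\Gamma\subset(U(k)\ltimes V)\times G_Y$.

The next proposition shows that the flat leaves are compact. See \cite{E} for nonpositive sectional curvature, and \cite{Ro} for a related Bochner argument.

\begin{prop}\label{lattice}
The group $\Lambda=\Gamma\cap V$ is a lattice in $V$, and $\Gamma V/V$ is discrete in $U(k)\times G_Y$.
\end{prop}

\begin{proof}
We use the metric $g(\tau)$. The group $H=\overline{\Gamma V}$ acts freely and properly on the frame bundle of $\tilde M$, preserving volume. Since $M$ has finite volume, a slice for this action shows that $\Gamma$ is a lattice in $H$. Thus $\Gamma\cap H^0$ is a lattice in $H^0$, which is solvable by Auslander's theorem. Let $\mathsf N\supset V$ be the nilradical of $H^0$. By Mostow's theorem $\Gamma\mathsf N$ is closed. Hence $H=\Gamma\mathsf N$ and $H^0=\mathsf N$. The conjugation action of $\mathsf N$ on $V$ is both unipotent and unitary, so it is trivial. Therefore $\mathsf N=V\times\mathsf N'$ with $\mathsf N'\subset G_Y$. It remains to show that $\mathsf N'$ is trivial.

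Suppose not. Let $\xi_1,\dots,\xi_d$ be a basis of the center $\mathfrak a\neq0$ of its Lie algebra. These are commuting Killing fields on $Y$. By Malcev's theorem, applied to the universal cover of $\mathsf N$, the adjoint action of $\Gamma$ preserves a lattice in $V\oplus\mathfrak a$. It is unitary on $V$, so it has determinant $\pm1$ on $\mathfrak a$. Thus
$$v=|\xi_1\wedge\dots\wedge\xi_d|$$
descends to $M$. It is not identically zero, because an effective proper action of an abelian group has trivial principal isotropy. Killing fields restrict to Jacobi fields and the curvature is bounded, so $\log v\leq C(1+\rho)$ on $B(\rho)$.

Consider a point where $v>0$. After a constant change of basis, the $\xi_i$ are orthonormal there. The functions $\langle\xi_i,\xi_j\rangle$ are invariant under every $\xi_l$, so their gradients $-2\nabla_{\xi_j}\xi_i$ are orthogonal to every $\xi_l$. As $\nabla\xi_i$ is skew, it follows that $|\nabla\xi_i|^2\geq2\sum_j|\nabla_{\xi_j}\xi_i|^2$. With the Riemannian Laplacian and Ricci tensor, Bochner's formula gives
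\begin{equation}\label{boch}
\Delta_{\mathbb R}\log v=\sum_i\big(|\nabla\xi_i|^2-\Ric(\xi_i,\xi_i)\big)-2\sum_{i,j}|\nabla_{\xi_j}\xi_i|^2>0.
\end{equation}
So for any $c$, the function $w=\max(\log v-c,0)$ is subharmonic on $M$ and has at most linear growth. Then
$$\int\chi^2|\nabla w|^2\leq4\int w^2|\nabla\chi|^2\leq C\,\mathrm{Vol}(M\setminus B(\rho))\longrightarrow0.$$
Hence $w$ is constant for every $c$, which contradicts \eqref{boch}.
\end{proof}

The linear parts in $U(k)$ of the elements of $\Gamma$ preserve $\Lambda$, so they form a finite group. Let $\Gamma_1\subset\Gamma$ be the subgroup with trivial linear part. Then $\Gamma_1/\Lambda$ is a discrete subgroup of $G_Y$ of finite covolume, and it also preserves $h_0$. It need not act freely.

\begin{prop}\label{alg}
Let $\Pi$ be a subgroup of finite index in $\Gamma_1/\Lambda$, and let $X=Y/\Pi$. Then $\Pi$ is finitely generated. If $\Pi$ acts freely, then $X$ is quasi-projective of log general type, and all its biholomorphisms are algebraic.
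\end{prop}

\begin{proof}
We regard $X$ as an orbifold, so tensors on $X$ are $\Pi$-invariant tensors on $Y$. A point is called regular if its stabilizer is trivial. Let $\omega$ be the K\"ahler form of $h$, scaled so that $-\omega\leq\Ric<0$. Put
$$\mathcal R_m=\{s\in H^0(X,K_X^m):\ |s|^\epsilon\in L^1\text{ for some }\epsilon>0\}.$$
Since the volume is finite, $\mathcal R=\bigoplus\mathcal R_m$ is a graded algebra. Let $\mathcal K$ be the field of quotients of elements of equal degree.

Given two regular points, take a compactly supported weight $\psi$ with the singularity $(r+1)\log|z|^2$ at both. For large $m$ we have $-(m-1)\Ric+\ddb\psi\geq-\Ric>0$. The $L^2$ estimate on complete K\"ahler manifolds \cite{D1}, whose proof is unchanged on $X$, now gives:
\begin{equation}\label{jets}
\text{for large $m$, the $L^2$ sections of $K_X^m$ realize all $1$-jets at the two points.}
\end{equation}

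\begin{claim}\label{bezout}
Let $s_0,\dots,s_l\in\mathcal R_m$ be not all zero, and let $\theta$ be the pullback of the Fubini--Study form by $[s_0:\dots:s_l]$, where this map is defined. Then $\int\theta^{r-1}\wedge\omega<\infty$. If $0\neq s\in\mathcal R_m$, then $2\pi\int_{\mathrm{div}(s)}\omega^{r-1}\leq m\int_X\omega^r$, and $|\nabla s|^\epsilon\in L^1$ for some $\epsilon>0$.
\end{claim}

\begin{proof}
Put $\sigma=\sum|s_j|^2$ and $u=1+\log(1+\sigma/\eta)$, with $\eta>0$. Then $u\in L^p$ for all $p<\infty$. Since $\ddb\log\sigma=\theta+m\Ric$ where $\sigma>0$,
\begin{equation}\label{omu}
\omega_u:=m\omega+\ddb u\geq\frac{\sigma}{\sigma+\eta}\,\theta+\frac{\eta\sqrt{-1}\,\partial\sigma\wedge\overline\partial\sigma}{\sigma(\sigma+\eta)^2}\geq0.
\end{equation}
We show by induction on $j\leq r$ that
$$\int u^p\omega_u^j\wedge\omega^{r-j}\leq m^j\int u^p\omega^r\qquad\text{for all }p>0.$$
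Let $\Theta=\omega_u^{j-1}\wedge\omega^{r-j}$. Integration by parts and Cauchy--Schwarz give
$$\int\chi^2u^p\,\ddb u\wedge\Theta\leq\frac1p\int u^{p+1}\sqrt{-1}\,\partial\chi\wedge\overline\partial\chi\wedge\Theta\leq\frac{C}{p\rho^2}\int u^{p+1}\omega\wedge\Theta.$$
The last integral is finite by the induction hypothesis. Letting $\rho\to\infty$ completes the step. Letting $p\to0$, we get $\int\omega_u^j\wedge\omega^{r-j}\leq m^j\int\omega^r$.

The first two assertions follow as $\eta\to0$, by Fatou's lemma and the Poincar\'e--Lelong formula. For a single section and $\eta=1$, \eqref{omu} shows that $|\nabla s|/(1+|s|^2)\in L^2$. H\"older's inequality gives the last assertion.
\end{proof}

\begin{claim}
The field $\mathcal K$ is finitely generated of transcendence degree $r$.
\end{claim}

\begin{proof}
This is Siegel's argument. By claim \ref{bezout} and Lelong's inequality, a nonzero $s\in\mathcal R_m$ vanishes to order at most $Cm$ at a fixed regular point. So $\dim\mathcal R_m\leq Cm^r$. By \eqref{jets}, choose $s_0,\dots,s_r\in\mathcal R_m$ such that the $f_j=s_j/s_0$ are algebraically independent. Let $t_0,t_1\in\mathcal R_{m'}$, and suppose that the powers $(t_1/t_0)^i$, $0\leq i<d$, are linearly independent over $\C(f_1,\dots,f_r)$. Multiplying the sections $t_0^{d-1-i}t_1^i$ by the monomials of degree $q$ in the $s_j$, we obtain
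$$d\binom{q+r}{r}\leq C(qm+dm')^r.$$
As $q\to\infty$, this gives $d\leq Cr!\,m^r$. By the primitive element theorem, $\mathcal K$ is finite over $\C(f_1,\dots,f_r)$.
\end{proof}

Let $\mathbf s=(s_0,\dots,s_l)$ be a system in some $\mathcal R_m$ whose ratios generate $\mathcal K$. Let $Z$ be the normalization of the Zariski closure of the image of $[s_0:\dots:s_l]$, so that $\C(Z)=\mathcal K$. Let $X_{\mathbf s}\subset X$ be the set over which this map, lifted to $Y$, is defined and immersive. It is the complement of a proper analytic subset, and it consists of regular points.

The induced map $X_{\mathbf s}\to Z$ is locally injective and $Z$ is normal of dimension $r$, so the map is a local biholomorphism. It is injective, because $\C(Z)$ separates regular points by \eqref{jets}. We thus view $X_{\mathbf s}$ as an open subset of $Z$.

\begin{claim}\label{zar}
The set $X_{\mathbf s}$ is Zariski open in $Z$.
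\end{claim}

\begin{proof}
Put $f_j=s_j/s_0$, $f=(f_1,\dots,f_r)$ and $J=s_0^{r+1}df_1\wedge\dots\wedge df_r$. The section $J$ is a polynomial in the $s_j$ and $\nabla s_j$, so it lies in $\mathcal R$ by claim \ref{bezout}. The set $X_{\mathbf s}$ is the union of the finitely many sets $\Omega=\{s_0J\neq0\}$ obtained by renumbering $\mathbf s$. It suffices to treat one nonempty $\Omega$. It lies in the Zariski open set $Z^0\subset Z$ where $Z$ is smooth, the zeroth homogeneous coordinate is nonzero, and $f$ is \'etale.

\emph{Step 1: $\Omega$ is Stein.} This is clear if $r=1$. Otherwise let $\psi$ be an open embedding of a Hartogs figure into $\Omega$. It lifts to $Y$, and the lift extends to the polydisc by theorem \ref{hartogs} applied to $h_0$. The pluricanonical form $\psi^*(s_0J)$ has no zero on the Hartogs figure, hence none on the polydisc. So the extension maps into $\Omega$. Thus the Riemann domain $f:\Omega\to\C^r$ is Hartogs pseudoconvex, and it is Stein by the theorem of Oka and Docquier--Grauert \cite{DG}.

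\emph{Step 2: integrable functions are rational.} Let $\Phi=1+\sum_{j=1}^l|f_j|^2=\sigma/|s_0|^2$, and let $dV$ be the pullback of Lebesgue measure by $f$. For an integer $e\geq r+1$ put
$$\mathcal A_e=\Big\{U\in\mathcal O(\Omega):\ \int_\Omega|U|\Phi^{-e}dV<\infty\Big\}.$$
Up to a constant factor, $dV=|J|^2|s_0|^{-2r-2}\omega^r$. So for $U\in\mathcal A_e$, the section $t=UJ^2s_0^{2(e-r-1)}$ satisfies $\int|t|\sigma^{-e}\omega^r<\infty$. In particular $t$ is locally integrable on $Y$, and therefore has at most simple poles along $\{s_0J=0\}$. Hence $s_0Jt$ is holomorphic. By H\"older's inequality it lies in $\mathcal R_{m'}$, with $m'$ independent of $U$. It follows that $\mathcal A_e$ is a finite dimensional subspace of $\mathcal K=\C(Z)$.

\emph{Step 3: the complement of $\Omega$ consists of poles.} Let $y_1,\dots,y_p$ generate the integral closure of $\C[f_1,\dots,f_l]$. They separate the points of $Z^0$, and $|y_i|\leq C\Phi^{e_0}$ for some integer $e_0\geq0$. Let $d$ bound the cardinality of the fibers of $f$ on $Z^0$, and take $e=de_0+2+r$. By step 2, the union $E$ of the polar sets of the elements of $\mathcal A_e$ is a proper algebraic subset of $Z^0$. It is disjoint from $\Omega$.

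Suppose that $\Omega\neq Z^0\setminus E$. As $Z^0\setminus E$ is connected, it contains a boundary point $a$ of $\Omega$. Take a neighborhood of $a$ which $f$ maps biholomorphically onto a ball, and a point $b\in\Omega$ in it. Let $\ell$ be the line through $f(a)$ and $f(b)$, with an affine coordinate $\lambda$ vanishing at $f(a)$. Then $a$ and $b$ lie on the same component $C_0$ of the smooth curve $f^{-1}(\ell)\subset Z^0$.

Choose a polynomial $q(y)$ of degree at most $d$ which equals $1$ at $a$ and vanishes at the other points of $f^{-1}(f(a))$. The function $u=q/(\lambda\circ f)$ on $f^{-1}(\ell)$ has a pole at $a$ and no other pole. Moreover,
$$\int_{f^{-1}(\ell)}|u|\Phi^{-de_0-2}\leq C\int_\ell|\lambda|^{-1}(1+|z|^2)^{-2}<\infty.$$
By step 1 and lemma \ref{OT}, some $U\in\mathcal A_e$ equals $u$ on $f^{-1}(\ell)\cap\Omega$. Thus $U$ and $u$ agree near $b$ on $C_0$, and hence as rational functions on $C_0$. But $U$ is regular at $a$, since $a\notin E$. This contradiction shows that $\Omega=Z^0\setminus E$.
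\end{proof}

By claim \ref{zar}, $X_{\mathbf s}$ is quasi-projective, so its fundamental group is finitely generated. Its preimage in $Y$ is a connected covering with deck group $\Pi$. Hence $\Pi$ is finitely generated.

From now on assume that $\Pi$ acts freely. Given systems $\mathbf s$ in $\mathcal R_m$ and $\mathbf t$ in $\mathcal R_{m'}$, take all monomials of degree $m'$ in $\mathbf s$ together with all monomials of degree $m$ in $\mathbf t$. The new system is defined and immersive wherever $\mathbf s$ or $\mathbf t$ is. So by \eqref{jets}, $X$ is the union of an increasing sequence $X_1\subset X_2\subset\cdots$ of sets of the form $X_{\mathbf s}$. The inclusions are birational and holomorphic, hence algebraic open immersions. We must show that the sequence stabilizes. A map from a variety to $X$ is called algebraic if it is a morphism into some $X_i$.

\begin{claim}\label{cstar}
Every algebraic map $\psi:\C^*\to X$ is constant.
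\end{claim}

\begin{proof}
Suppose that $\psi$ maps into $X_i$, and let $\overline X_i$ be a smooth projective compactification. A projective embedding of $\overline X_i$ is given by elements of $\mathcal K$, hence by a system in $\mathcal R$. By claim \ref{bezout}, $\omega$ has finite mass on $\overline X_i$. By the Skoda--El Mir theorem it extends to a closed positive current, whose local potentials are smooth on $X_i$. This current pulls back to a finite measure under the extension $\mathbb P^1\to\overline X_i$ of $\psi$. Thus $\psi$ has finite area for $h$, and so for $h_0$.

View $\C^*$ as a flat cylinder. Since $h_0$ has nonpositive holomorphic sectional curvature, $|\psi'|^2_{h_0}$ is subharmonic. Its averages over circles form a nonnegative, convex, integrable function on $\mathbb R$. Such a function is zero.
\end{proof}

\begin{claim}\label{proper}
Let $W$ be a projective manifold, $B\subset W$ a simple normal crossing divisor, and $\psi:W\setminus B\to X$ an algebraic map. Then there is a union $B'$ of components of $B$ such that $\psi$ extends to a proper algebraic map $W\setminus B'\to X$.
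\end{claim}

\begin{proof}
Let $W^\circ$ be the largest open set to which $\psi$ extends holomorphically. For large $i$, the preimage of $X_i$ in $W^\circ$ is the domain of the rational map $W\dashrightarrow X_i$. An increasing sequence of Zariski open subsets of $W$ stabilizes. So $W^\circ$ is Zariski open and $\psi$ is algebraic on it. By theorem \ref{hartogs}, the complement of $W^\circ$ has no component of codimension at least two. It is therefore a union $B'$ of components of $B$.

Fix $p\in X$. Let $\Sigma$ be the closed set of $w\in W$ such that $(w,p)$ lies in the closure of the graph of $\psi$. For properness it suffices to show that $\Sigma\subset W^\circ$ for each $p$. Choose $X_i$ containing $p$ and the image of $\psi$. By Hironaka's theorem \cite{K}, there are blowups
$$W_q\to\dots\to W_0=W$$
such that $W_q\to\overline X_i$ is a morphism. Each center is smooth, lies in the preimage of $B$, and has normal crossings with it. Define $W_j^\circ$ and $\Sigma_j$ in $W_j$ as above. Clearly $\Sigma_q\subset W_q^\circ$. We assume that $\Sigma_{j+1}\subset W^\circ_{j+1}$ and prove the same for $j$.

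Let $w\in\Sigma_j$. It has a preimage $w'\in\Sigma_{j+1}$, and $\psi(w')=p$. We may assume that $w$ lies on the center, so that its fiber is a projective space $F=\mathbb P^c$. In suitable coordinates, each boundary component of $W_{j+1}$ contains $F$, misses $F$, or meets $F$ in a coordinate hyperplane. Since $w'\in W_{j+1}^\circ$, no component of $W_{j+1}\setminus W^\circ_{j+1}$ contains $F$. Hence $W^\circ_{j+1}$ contains the torus $(\C^*)^c\subset F$.

By claim \ref{cstar}, $\psi$ is constant on this torus, and by continuity at $w'$ its value is $p$. Since $\Sigma_{j+1}$ is closed, $F\subset\Sigma_{j+1}\subset W^\circ_{j+1}$ and $\psi(F)=\{p\}$. So a neighborhood of $F$ maps into a coordinate ball about $p$. By Riemann's extension theorem, $w\in W_j^\circ$.
\end{proof}

Apply claim \ref{proper} to the inclusion of $X_1=W\setminus B$ in $X$. The image of the extension is closed, dense, and contained in some $X_i$. Therefore $X=X_i$ is quasi-projective, with function field $\mathcal K$.

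Let $(\overline X,D)$ be a normal crossing compactification. Since the volume is finite, $L^2$ sections of $K_X^m$ satisfy $\int|s|^{2/m}\omega^r<\infty$. This integral does not depend on the metric, and its finiteness implies that $s$ extends to a section of $m(K_{\overline X}+D)$. So $K_{\overline X}+D$ is big by \eqref{jets}. The sections with $\int|s|^{2/m}\omega^r<\infty$ lie in $\mathcal R$ and are preserved by every biholomorphism. Their ratios separate points, and so generate $\mathcal K$. Hence biholomorphisms preserve $\mathcal K$ and are algebraic. This proves proposition \ref{alg}.
\end{proof}

We can now prove theorem \ref{main}.

\medskip
\textbf{The fibration.}
By proposition \ref{alg}, $\Gamma$ is finitely generated. Write its action as
$$\gamma(w,y)=(A(\gamma)w+b(\gamma),\gamma y).$$
Then $b:\Gamma\to V$ is a cocycle which restricts to the identity on $\Lambda$. In a basis of $\Lambda$, these conditions are linear equations with rational coefficients for the values of $b$ on finitely many generators. So they also have a solution $b_0$ with values in $\frac1q\Lambda$, for some integer $q$. The pair $(A,b_0)$ maps $\Gamma$ onto a finite group of affine automorphisms of the torus $T=V/\Lambda$. Let $\Gamma'\supset\Lambda$ be the kernel, and put $\Pi=\Gamma'/\Lambda$.

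The cocycle $c=b-b_0$ induces a homomorphism $\Pi\to V$, and $\Pi$ acts on $T$ by the translations $c$. An element of $\Pi$ which fixes a point of $Y$ has finite order, so $c$ vanishes on it. It then fixes a point of $T\times Y=\tilde M/\Lambda$, and is trivial. Thus $N=Y/\Pi$ is a manifold, and
$$M'=\tilde M/\Gamma'=(T\times Y)/\Pi\longrightarrow N$$
is a flat torus bundle, locally a metric product for $g$. By proposition \ref{alg}, $N$ is quasi-projective of log general type. If $k=0$, then $M=N$. In that case the automorphism group is finite, since a variety of log general type has only finitely many algebraic automorphisms \cite[Theorem 11.12]{I}.

\medskip
\textbf{The rank.}
On $N$ we have $\Ric(h)-\Ric(h_0)=\ddb\varphi$, where $\varphi$ is the integral of the scalar curvature over $0\leq t\leq\tau$. By Shi's estimate, $\nabla\varphi$ is bounded. So $\Ric(h)^r-\Ric(h_0)^r$ is the differential of a bounded form. As the volume is finite, Stokes' theorem with the cutoffs $\chi$ gives
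$$\int_N(-\Ric(h_0))^r=\int_N(-\Ric(h))^r>0.$$
Hence $r=\dim N$ is the maximal rank of $\Ric(g)$.

\medskip
\textbf{The compactification.}
The finite group $G=\Gamma/\Gamma'$ acts algebraically on $N$. Choose a $G$-equivariant projective normal crossing compactification $(\overline N,D)$. By Deligne \cite{De}, logarithmic forms are closed and
$$H^1(N,\C)=H^0(\overline N,\Omega^1(\log D))\oplus\overline{H^0(\overline N,\Omega^1)}.$$
Write the class $c\in H^1(N,\C)\otimes_\C V$ accordingly as $\alpha+\beta$. The cocycle identity gives $c(\gamma\gamma'\gamma^{-1})=A(\gamma)c(\gamma')$ for $\gamma\in\Gamma$ and $\gamma'\in\Gamma'$. Hence $\gamma^*\alpha=A(\gamma)\alpha$.

Thus $dw-\alpha$ is a flat holomorphic connection on the principal $T$-bundle $M'\to N$, and $G$ preserves its horizontal foliation. Its holonomy is given by the periods of $\beta$. So the holonomy is trivial over $U\cap N$ for every small ball $U\subset\overline N$. The flat trivializations over these sets extend $M'$ to a flat $T$-bundle $\overline{M'}\to\overline N$. The local product metrics make $\overline{M'}$ a compact K\"ahler manifold.

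In flat trivializations, the elements of $G$ have the form $(w,y)\mapsto(Aw+\text{const},\gamma y)$, so they extend to $\overline{M'}$. The quotient $\overline{M'}/G$ is a compact K\"ahler space \cite{V}, and $M$ is a Zariski open subset contained in its smooth locus. Resolving the singularities by blowups completes the proof of theorem \ref{main}. \qed

\section{\bf The proof of theorem \ref{example}}

By taking products with $\mathbb P^{n-2}$, we may assume that $n=2$. We use the description of toric K\"ahler metrics due to Guillemin \cite{Gu} and Abreu \cite{Ab}. Edges of cusp type appear in \cite{AAS}, and examples with infinite topology and infinite volume appear in \cite{AKL}.

\medskip
\textbf{The polygon.}
For $a\in\{0,\pm1,\pm2,\pm4,\pm8,\dots\}$ put
$$\ell_a(x,y)=(a^2-1)y-ax+1.$$
Each $d\ell_a$ is a primitive integral covector. The lines $\ell_a=0$ are distinct tangents to the ellipse $x^2=4y(1-y)$. So $\overline P=\bigcap_a\{\ell_a\geq0\}$ is a compact convex polygon in $\{0\leq y\leq1\}$ with one edge for each $a$, and the edges accumulate only at the origin. Consecutive values $a,a'$ give the vertex $(a+a',1)/(aa'+1)$. It follows that $x^2\leq\frac92y$ on $\overline P$.

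Call the edges with $a=1,4,16,\dots$ \emph{filled}. No two filled edges are adjacent. Let $P$ be the interior of $\overline P$, and let $P'$ be the union of $P$ and the open filled edges.

\medskip
\textbf{The metric.}
Fix two smooth convex functions on $(0,\infty)$ which vanish on $[\frac12,\infty)$, and whose second derivatives on $(0,\frac14]$ are $1/(2t)$ and $1/t^2$. Let $F_a$ be the first function for filled edges and the second for the others. Put
$$u=u_0+\sum_aF_a(\ell_a),\qquad u_0=-\log(5y-x^2).$$
The sum is locally finite where $y>0$, and $u_0$ is smooth and strictly convex near $\overline P\setminus\{0\}$. Let $H=(H^{ij})$ be the inverse of the Hessian $(u_{ij})$. With $(x^1,x^2)=(x,y)$, the metric
$$g=u_{ij}\,dx^idx^j+H^{ij}\,d\theta_id\theta_j$$
on $M_0=P\times(\mathbb R/2\pi\mathbb Z)^2$ is K\"ahler.

Let $M$ be obtained from $P'\times(\mathbb R/2\pi\mathbb Z)^2$ by collapsing, over each open filled edge, the circle generated by $d\ell_a$. Near such an edge, $u-\frac12\ell_a\log\ell_a$ is smooth and strictly convex. This is Guillemin's boundary condition, so $g$ extends to a smooth K\"ahler metric on $M$. Its volume is $4\pi^2\,\mathrm{area}(P)<\infty$.

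We have $(u_{ij})\geq du_0\otimes du_0$. Near an unfilled edge we also have $(u_{ij})\geq d\log\ell_a\otimes d\log\ell_a$. So the projection of a curve of finite length stays away from the origin and from the closed unfilled edges. It therefore stays in a compact subset of $P'$. Since $M\to P'$ is proper, $g$ is complete.

\medskip
\textbf{The curvature.}
Up to a universal constant factor \cite{Do},
\begin{equation}\label{don}
|R|^2=\sum_{i,j,k,l}\partial_k\partial_lH^{ij}\;\partial_i\partial_jH^{kl}.
\end{equation}
The right side is invariant under all real affine changes of coordinates.

Suppose that $|R|\to\infty$ along a sequence of points of $P$. For each point choose $j\geq0$ with $4^jy\in[\frac14,1]$, and use the coordinates $(X,Y)=(2^jx,4^jy)$. Then
$$u_0=-\log(5Y-X^2)+\text{const},\qquad\ell_a=(b^2-4^{-j})Y-bX+1,\quad b=2^{-j}a.$$
Pass to a subsequence along which the rescaled points converge to a point $q$, and $j$ is either constant or tends to infinity with fixed parity. At $q$ we have $5Y-X^2\geq\frac18$.

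Near $q$, we have $\ell_a>\frac12$ when $|b|$ is large. If $j\to\infty$, the same holds when $|b|$ is small. So only a fixed finite set of values $b$ contributes to $u$ near $q$. For each of them the function $F_a$ is fixed, and $\ell_a$ converges. The limits define distinct tangent lines to a conic, which is the parabola $X^2=4Y$ if $j\to\infty$. Hence at most two of the limits vanish at $q$, and their differentials are independent.

Complete the corresponding functions $\ell_a$ to a convergent sequence of affine coordinates $(t_1,t_2)$. Let $v$ be the sum of $u_0$ and the remaining terms of $u$. Near $q$, its Hessian $D^2v$ converges smoothly to a positive definite limit. If $t_i$ is one of the chosen $\ell_a$, put $e_i=1$, and put $\kappa_i=2t_i$ or $t_i^2$ according as the edge is filled or not. Otherwise put $e_i=0$ and $\kappa_i=1$. With $E=\mathrm{diag}(e_i)$ and $\kappa=\mathrm{diag}(\kappa_i)$,
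$$H=(\kappa\,D^2v+E)^{-1}\kappa.$$
In the limit, the determinant of $\kappa D^2v+E$ at $q$ equals $1$, a diagonal entry of $D^2v$, or $\det D^2v$. In each case it is positive. So the second derivatives of $H$ stay bounded near $q$. This contradicts \eqref{don}, and the curvature is bounded.

\medskip
\textbf{The topology.}
The set $M\setminus M_0$ is a closed complex curve with infinitely many components, one cylinder for each filled edge. By the Thom isomorphism, $H_2(M,M_0)$ is free of infinite rank. The exact sequence
$$H_2(M)\to H_2(M,M_0)\to H_1(M_0)=\mathbb Z^2$$
gives $b_2(M)=\infty$. A Zariski open subset of a compact complex space has finitely generated homology, because the pair can be triangulated. This proves theorem \ref{example}. \qed

\section{\bf The proof of theorem \ref{finite}}

Let $(M,g)$ be as in the theorem, with K\"ahler form $\omega$. The sign condition and the Ricci bound imply that the curvature is bounded. By theorem \ref{main}, $M=\overline M\setminus D$, where $\overline M$ is a projective manifold, $D$ has simple normal crossings, and $K_{\overline M}+D$ is big. We first prove a version of the Ahlfors--Yau Schwarz lemma for volumes.

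\begin{claim}\label{volume}
$(2\pi)^n\vol(K_{\overline M}+D)\leq\int_M\omega^n$.
\end{claim}

\begin{proof}
For rational $\beta<1$ close to $1$, the pair $(\overline M,\beta D)$ is klt of general type. By \cite{BCHM} and \cite{EGZ} it carries a singular K\"ahler--Einstein metric, whose volume form $\mu$ has total mass $(2\pi)^n\vol(K_{\overline M}+\beta D)$. In local coordinates on $M$, the density of $\mu$ is $e^\psi$ with $\psi$ plurisubharmonic. On a Zariski open set, $\psi$ is smooth and $(\ddb\psi)^n=\mu$.

Put $w=\log(\mu/\omega^n)$. The arithmetic-geometric mean inequality and $\Ric\geq-\omega$ give $\Delta w\geq ne^{w/n}-n$ in the sense of distributions on $M$. So $w_+=\max(w,0)$ is a locally bounded subharmonic function with $\Delta w_+\geq w_+^2/(2n)$. Multiplying by $\chi^6w_+$ and integrating by parts, we find
$$\int\chi^6w_+^3\leq C\int\chi^4w_+^2|\nabla\chi|^2\leq C\Big(\int\chi^6w_+^3\Big)^{2/3}\Big(\int|\nabla\chi|^6\Big)^{1/3}.$$
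The last factor tends to zero as $\rho\to\infty$. Hence $\mu\leq\omega^n$. Integrate and let $\beta\to1$.
\end{proof}

We use the following consequence of \cite[Theorem 1.3]{HMX2} and \cite[Lemma 2.3.4 and Theorem 3.1]{HMX1}. The families there are made log smooth by stratifying the base and resolving.

\begin{theorem}[Hacon--McKernan--Xu]\label{hmx}
Consider projective simple normal crossing pairs $(\overline M,D)$ of dimension $n$, with $D$ reduced and $0<\vol(K_{\overline M}+D)\leq v'$. These volumes have a positive lower bound depending only on $n$. Moreover, there are finitely many log smooth projective families, over varieties of finite type, with the following property. Each such pair admits a birational map $\psi:W\dashrightarrow\overline M$ from a member $(W,B)$ of one of the families, such that $B$ contains the strict transform of $D$ and every $\psi$-exceptional divisor.
\end{theorem}

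Claim \ref{volume} and theorem \ref{hmx} give the lower bound for the volume of $M$. They also give a map $\psi:W\dashrightarrow\overline M$ as above, with families depending only on $n$ and $v$.

A prime divisor of $W$ not contained in $B$ is mapped onto a divisor not contained in $D$. So $\psi$ is a morphism from $W\setminus B$ to $M$ outside a set of codimension at least two. By theorem \ref{hartogs} it is a morphism on all of $W\setminus B$. By claim \ref{proper}, applied with $X=M$, it extends to a proper birational morphism
$$W\setminus B'\longrightarrow M,$$
where $B'$ is a union of components of $B$.

A proper birational morphism of smooth varieties induces an isomorphism of fundamental groups. It has degree one, so by Poincar\'e duality $H_*(M,\mathbb Z)$ is a direct summand of $H_*(W\setminus B',\mathbb Z)$. Log smooth projective families are topologically locally trivial, so the manifolds $W\setminus B'$ fall into finitely many homeomorphism types. This leaves finitely many possibilities for $\pi_1(M)$ and $H_*(M,\mathbb Z)$. If the sectional curvature is nonpositive, then $M$ is aspherical, and $\pi_1(M)$ determines its homotopy type. \qed

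\end{document}
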